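\documentclass[aps,prb,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\K}{{\cal K}}
\newcommand{\T}{{\cal T}}
\newcommand{\W}{{\cal W}}
\newcommand{\OO}{\Omega\otimes\Omega}
\newcommand{\negl}{O(L^{-\infty})}
\newcommand{\dmu}{\delta\mu}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\begin{document}

\title{Exact critical behavior of two-dimensional lattice bosons along the Mott lobes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We present a rigorous analysis of the density-driven Mott transition in the two-dimensional Bose-Hubbard model at zero temperature. The only assumption is that the insulator has a nonzero particle-hole gap, so that the results apply to the whole boundary of a Mott lobe except its tip, with no smallness condition on $t/U$. By considering two copies of the system, we obtain a loop representation with positive weights and a set of correlation inequalities. We show that the critical excitations are quasi-particles with a finite effective mass $m^*$, whose repulsion takes at low energy the universal logarithmic form of the dilute Bose gas. At a distance $\dmu$ from the lobe, the density departs from its integer value by $(m^*/4\pi)\dmu\ln(1/\dmu)$ to leading order. This establishes, with its exact amplitude, the logarithmic correction to mean-field behavior predicted by Fisher {\it et al.} and observed in the nonperturbative renormalization-group approach of Ran\c{c}on and Dupuis.
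\end{abstract}
\maketitle

\section{Introduction}

Since the work of Fisher {\it et al.},\cite{Fisher89} the Bose-Hubbard model has been the standard example of a quantum phase transition between an insulator and a superfluid. Scaling arguments predict two kinds of critical behavior. At the tip of a Mott lobe the density does not change and the transition is of the XY type. At any other (generic) point, the excess particles or holes should form a dilute Bose gas, with dynamical exponent $z=2$. Two is then the upper critical dimension, and the equation of state should carry the logarithm found by Schick for a dilute gas in the plane.\cite{Schick71,Fisher88,Sachdev94}

Ran\c{c}on and Dupuis\cite{Rancon11} confirmed this picture within a nonperturbative renormalization group (NPRG) which starts from the limit of decoupled sites. In two dimensions, the numerical solution of their flow equations shows logarithmic corrections and a diverging compressibility at generic transition points. The description in terms of a dilute gas of quasi-particles was then developed with the NPRG and the strong-coupling random-phase approximation,\cite{Rancon12,RPA25} and the NPRG treatment of the planar gas has recently been extended to strong interactions.\cite{Rabahi26} These calculations rest on approximations whose error is not controlled.

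In this paper, we determine the critical behavior at the generic transition in two dimensions without approximation. Let $\mu_-<\mu_+$ be the edges of the Mott phase of density $\bar n$ at a given $t/U$, and $m^*_\pm$ the effective masses of the particle and hole excitations. We prove that these masses are finite and that the density satisfies
\beq
n(\mu_\pm\pm\dmu)=\bar n\pm\frac{m^*_\pm}{4\pi}\,\dmu\,\ln\frac1{\dmu}\,[1+o(1)]\qquad(\dmu\to0^+),
\label{main}
\eeq
however small the gap $\mu_+-\mu_-$ may be.

The published rigorous results known to us do not reach this regime. The energy of the dilute gas is known in the two-dimensional continuum\cite{Lieb01,Fournais24} and on three-dimensional lattices,\cite{Mokrzanski26} but there the bosons are added to the vacuum and their Hamiltonian is explicit. For $\bar n\geq1$, the Mott phase and its quasi-particles have been constructed by expansions in $t/U$,\cite{Fernandez06,Yarotsky06,Yarotsky04} and the mean-field energy has been justified at large coordination number.\cite{Farhat26} Near the tip of a lobe there is no such expansion parameter. It is then not clear {\it a priori} that the quasi-particles are mobile, or that they repel each other.

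By contrast, our approach relies on positivity and needs only the gap. Its ingredients have well-known ancestors. Duplicated variables go back to Lebowitz,\cite{Lebowitz74} and we combine them with loop representations\cite{Toth93} and path switching.\cite{Aizenman82,Engelenburg23} The closest work is that of Heeney {\it et al.},\cite{Heeney26} who use two copies of the spin-$\frac12$ XY model to prove a Simon inequality\cite{Simon80} of the same form as Eq.~(\ref{simon}) below. The comparison between a lattice and its double cover is the analog of inequalities for graphical models.\cite{Ruozzi12} The isolation of the quasi-particle band is an Ornstein-Zernike property,\cite{Campanino03} which we derive from a minorization of the Doeblin type. We also use Lee-Yang zeros\cite{Newman75,Lieb81,Borcea09} and the meeting times of random walks on a torus.\cite{Cox89}

The plan of the paper is the following. In Sec.~\ref{sec_dup}, we state the result precisely, introduce the duplicated model and derive the correlation inequalities. The one-particle spectrum is obtained in Sec.~\ref{sec_one}. In Sec.~\ref{sec_int}, we show that two quasi-particles propagate freely when far apart, and behave as impenetrable objects on a logarithmic scale. This gives the energy of a finite number of them on a large lattice. In Sec.~\ref{sec_crit}, we deduce matching upper and lower bounds on the pressure in the thermodynamic limit. Section~\ref{sec_conclu} collects our conclusions, and technical estimates are proved in the appendices.

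\section{Duplicated Bose-Hubbard model}
\label{sec_dup}

We consider the Hamiltonian
\beq
H=-t\sum_{\la r,r'\ra}(b^\dagger_rb_{r'}+{\rm h.c.})+\frac U2\sum_rn_r(n_r-1)\qquad(t,U>0)
\eeq
on a periodic square lattice $\Lambda$ with $V$ sites and unit spacing. The sides of $\Lambda$ are powers of 2, either equal or in the ratio 2, so that each lattice is a double cover of the previous one. Unless otherwise stated, $\Lambda$ is an $L\times L$ square. We denote by $E(N)$ the ground-state energy of $N$ bosons, fix an integer $\bar n\geq1$, and set $\mu_{\pm,\Lambda}=\pm[E(\bar nV\pm1)-E(\bar nV)]$. The Mott phase is defined by the existence of $\mu_0$ and $\Delta>0$ such that
\beq
\mu_{-,\Lambda}+\Delta\leq\mu_0\leq\mu_{+,\Lambda}-\Delta\qquad\mbox{for all large }\Lambda .
\label{mott}
\eeq
This is our only assumption. It is the usual gap criterion of strong-coupling expansions and Monte Carlo simulations.\cite{Freericks96,Capogrosso08} It holds for small $t/U$,\cite{Yarotsky06} and the simulations find a gap up to $t/U\simeq0.06$ when $\bar n=1$.

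We shall show that $\mu_{\pm,\Lambda}$ and $E(\bar nV)/V$ have limits $\mu_\pm$ and $e_0$. The pressure $P(\mu)$ is the limit of $P_\Lambda(\mu)=\max_N[\mu N-E(N)]/V$. It equals $P_{\rm Mott}(\mu)=\mu\bar n-e_0$ between $\mu_-$ and $\mu_+$. Our main result is
\beq
(P-P_{\rm Mott})(\mu_\pm\pm\dmu)=\frac{m^*_\pm}{8\pi}\,\dmu^2\ln\frac1{\dmu}\,[1+o(1)],
\label{press}
\eeq
where $m^*_\pm\in(0,\infty)$ is defined by the one-particle propagator [Eq.~(\ref{prop})].

We treat the upper edge and write $m^*=m^*_+$; the lower edge is discussed in Sec.~\ref{subsec_eos}. Let
\beq
K=H-E(\bar nV)-\mu_{+,\Lambda}(N-\bar nV).
\eeq
We denote by $\Omega$ the ground state for $N=\bar nV$, and by $E_j$ the lowest eigenvalue of $K$ for $N=\bar nV+j$, so that $E_0=E_1=0$. For two lists $X,Y$ of $j$ space-time points, we define the nonnegative correlation function
\beq
G(X;Y)=\Big\la\Omega,T_\tau\prod_{y\in Y}b(y)\prod_{x\in X}b^\dagger(x)\,\Omega\Big\ra ,
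\eeq
where the imaginary-time evolution is generated by $K$. For $j=1$ we write $G(r,\tau)$, with Fourier transform $G(k,\tau)$ and $\bar G(\tau)=G(k=0,\tau)$. We also set $\bar b=V^{-1/2}\sum_rb_r$. The positive constants $C,c$ may depend on the parameters in (\ref{mott}) and on fixed numbers such as $j$, but not on $L$. The notation $O(x^{-\infty})$ means $O(x^{-l})$ for every $l$.

\subsection{Positivity}

We take two independent copies $b,b'$ of the system, with Hamiltonian $\K=K\otimes1+1\otimes K$, and introduce two ``colors'' of bosons by
\beq
b=\frac{p-iq}{\sqrt2},\qquad b'=\frac{p+iq}{\sqrt2}.
\eeq
The hopping has the same form for $p$ and $q$ as for $b$ and $b'$, while the on-site interaction becomes
\beq
\frac U2\nu(\nu-1)-\frac U4(p^{\dagger2}+q^{\dagger2})(p^2+q^2),\qquad \nu=p^\dagger p+q^\dagger q .
\label{int}
\eeq
In the occupation-number basis of $p$ and $q$, all off-diagonal elements of $\K$ are nonpositive, and $\T^\tau=e^{-\tau\K}$ has nonnegative entries. Inequalities between vectors, their products, and the notations $|f|$ and $f_\pm=\max(\pm f,0)$ always refer to this basis. The exchange of the two copies is the operator $(-1)^{N_q}$. The exchange $S$ of the two colors is another symmetry.

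Consider the sector with $2N$ particles and $N_p,N_q$ even. It has a nonnegative ground state, which overlaps the strictly positive vector $\Theta_N=(\bar b^\dagger\bar b'^\dagger)^N|0\ra$. Since $\Theta_N$ has $N$ particles in each copy, the ground-state energy of $H\otimes1+1\otimes H$ is $2E(N)$. Evolving $\Theta_{\bar nV}$ also shows that $\OO\geq0$. The same sector contains the symmetrized product of the ground states with $N+1$ and $N-1$ particles. Hence $E(N)$ is convex.

When $N_p$ and $N_q$ are odd, we use instead the positive vector $\bar p^\dagger\bar q^\dagger\Theta_{N-1}$, for which the particle numbers of the two copies differ by 2. The ground-state energy is now $E(N+1)+E(N-1)$. This sector contains the antisymmetrized product of $\Omega$ with any excited state of the same particle number. We conclude that $K\geq0$, and that
\beq
K\geq2\Delta\quad\mbox{for $N<\bar nV$, and on the complement of $\Omega$ for $N=\bar nV$.}
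\label{gap}
\eeq

\subsection{Loop representation and correlation inequalities}

In this section we work at chemical potential $\mu_0$ and inverse temperature $\beta$, and let $\beta\to\infty$ at the end. The resulting inequalities also hold for $G$, since a change of chemical potential multiplies both sides by the same factor.

In first quantization, each boson has a position and a color $\alpha$, and the last term in (\ref{int}) reads $-\frac U2\sum_{i<l}\delta_{r_i,r_l}\sum_{\alpha,\alpha'}|\alpha\alpha\ra\la\alpha'\alpha'|_{il}$. We expand $e^{-\beta\K}$ in this term and in the hopping, and write the Bose symmetrization as a sum over permutations. All weights are positive. The color is constant along a world line, and a vertex joins its two incoming lines to each other and its two outgoing lines to each other. A configuration thus consists of closed loops, each giving a factor 2, and of open paths which connect the inserted operators in pairs. If the $i$th operator is $e_i\cdot(p,q)$ or $e_i\cdot(p^\dagger,q^\dagger)$, the correlation function equals
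\beq
\sum_{{\rm pairings}\ \pi}W_\pi\prod_{(i,l)\in\pi}e_i\cdot e_l ,
\eeq
where $W_\pi\geq0$ does not depend on the vectors $e_i$.

The operators $b^\dagger$ and $b'$ correspond to $e_+=(1,i)/\sqrt2$, and $b$ and $b'^\dagger$ to $e_-=(1,-i)/\sqrt2$. Since $e_+\cdot e_-=1$ and $e_\pm\cdot e_\pm=0$, a product $G(X;Y)G(X';Y')$ is the sum of $W_\pi$ over the pairings in which every path joins an $e_+$ to an $e_-$. This condition is preserved if we {\it switch} a path, i.e., transfer each of its two ends to the other copy.

Let $D_l=G(x_1;y_l)\,G(X\setminus x_1;Y\setminus y_l)$. Switching the path which starts at $x_1$ in $G(X;Y)$ gives the Gaussian inequality
\beq
G(X;Y)\leq\sum_lD_l .
\label{gauss}
\eeq
Switching the path which ends at $y_1$ in $D_1$ gives a contribution either to $G(X;Y)$ or to another $D_l$, so that
\beq
G(X;Y)\geq D_1-\sum_{l\neq1}D_l .
\label{lower}
\eeq
Finally, in $G(x,x';y,y')G(w;z)$ the point $x$ is joined to $w$, $y$ or $y'$. Switching its path gives
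\beq
G(x,x';y,y')G(w;z)\leq G(w,x';y,y')G(x;z)+G(x,w;y,z)G(x';y')+G(x,w;y',z)G(x';y).
\label{tri}
\eeq

We can also {\it cut} a line, at a given time or at a jump. This amounts to inserting a creation and an annihilation operator, with a factor $t\,d\tau$ in the case of a jump. Suppose that every path of $G(X;Y)$ is cut once. If $X$ and the new annihilation operators are put in the copy $b'$, and $Y$ and the new creation operators in the copy $b$, then every half path joins an $e_-$ to an $e_+$. For any time that separates $X$ from $Y$ we thus obtain
\beq
G(X;Y)\leq\sum_{X'\in\Lambda^j}G(X;X')\,G(X';Y),
\label{submult}
\eeq
with $X'$ taken at that time. (A path may avoid this time by going around the time circle. Cutting it at $\tau=\beta/2$ shows that its weight vanishes as $\beta\to\infty$.) Similarly, if the bonds $(u,v)$ form the boundary of a region which contains $x$ but not $y$,
\beq
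G(x;y)\leq t\sum_{(u,v)}\int d\tau\,\big[G(x;u,\tau)G(v,\tau;y)+G(x;v,\tau)G(u,\tau;y)\big].
\label{simon}
\eeq

\subsection{Mott insulator}

Let $G_0$ be the ground-state propagator at chemical potential $\mu_0$. From
\beq
(\mu_{+,\Lambda}-\mu_0)\|\bar b^\dagger\Omega\|^2+(\mu_0-\mu_{-,\Lambda})\|\bar b\,\Omega\|^2\leq\la\Omega,[\bar b,[H-\mu_0N,\bar b^\dagger]]\Omega\ra=2U\bar n-4t-\mu_0
\eeq
we deduce that both norms are bounded. They are at least 1, so the $\mu_{\pm,\Lambda}$ are bounded too. Moreover $\sum_rG_0(r,\tau)\leq Ce^{-\Delta|\tau|}$. There is therefore a box around the origin, of bounded size, for which $t\sum_{(u,v)}\int d\tau\,[G_0(u,\tau)+G_0(v,\tau)]\leq1/2$. Iterating (\ref{simon}) shows that $G_0$ decays exponentially in space as well as in time. It follows that
\beq
G(r,\tau)\leq Ce^{-c|r|+C\tau},\qquad\bar G(\tau)\leq C\qquad(\tau\geq0).
\label{decay}
\eeq

In Appendix~\ref{app_fs} we compare $\Lambda$ with its double cover. For bounded $\mu$ we obtain
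\beq
P(\mu)\leq P_\Lambda(\mu)\leq P(\mu)+C/L .
\label{cover}
\eeq
We also find that $E(\bar nV)/V$ and $G_0(r,\tau)$, for $|\tau|\leq L$, converge with errors $O(e^{-cL})$.

Lastly, we need to control local insertions. Let $B_u$ be the sum of $\nu_u^2$, of $p_u^{\dagger2}q_u^2+{\rm h.c.}$, and of all hopping operators of either color into or out of the site $u$. Its entries are nonnegative. We show in Appendix~\ref{app_loc} that $\nu_u^2\leq C(\K+1)$ as an operator, and that for $f,f'\geq0$ and $a\geq1$
\beq
\int_0^1ds\,\la f,\T^{a+s}B_u\T^{a+1-s}f'\ra\leq Ca\,\la f,\T^{2a+1}f'\ra+Ce^{-ca}\|f\|\|f'\| .
\label{ins}
\eeq

\section{Low-energy spectrum}
\label{sec_one}

\subsection{Gap in the one-particle sector}
\label{subsec_gap}

We consider the duplicated sector with $2\bar nV+1$ particles and $N_q$ even, and take $a=\ln^2L$. For a state $\xi$ with $\bar nV+1$ bosons, let $\xi^\pm=(\xi\otimes\Omega\pm\Omega\otimes\xi)/\sqrt2$. By (\ref{gap}), if $\|f\|\leq1$ and $s\geq0$, then $\T^{a+s}f$ is of the form $\xi^+$ up to an error $\negl$. The operators used below have norms bounded by powers of $V$ in this sector, so that such errors remain negligible. We define
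\beq
w_u(\tau)=\T^\tau p_u^\dagger\,\OO=(e^{-\tau K}b_u^\dagger\Omega)^+\geq0,\qquad
\W_e=\sum_u\int_0^1ds\,|w_u(a+s)\ra\la w_{u+e}(a+1-s)| ,
\eeq
where $e$ is zero or a unit vector. Let us show that, for $f,f'\geq0$ of norm at most 1,
\beq
\kappa\la f,\W_ef'\ra-\negl\leq\la f,\T^{2a+1}f'\ra\leq\la f,\W_0f'\ra+\negl,\qquad\kappa=c\,a^{-3}.
\label{doeblin}
\eeq

The upper bound follows from particle-number conservation. With $R=\sum_uq_u^\dagger p_u$, we have $R-R^\dagger=-i(N-N')$ and $R+R^\dagger=-i\sum_u(b_u^\dagger b'_u-{\rm h.c.})$. The operator $R-R^\dagger$ generates color rotations, and its square is $-1$ on the states $\xi^\pm$. On $\xi^+$ it therefore coincides with the rotation by $\pi/2$, which acts as $S$ when $N_q$ is even. Thus $S\xi^+=-i\xi^-$. Take $F=\T^{a+s}f\simeq\xi^+$ and $F'=\T^{a+1-s}f'\simeq\xi'^+$. As $SF$, $F'$ and $R^\dagger$ are nonnegative, we have, up to $\negl$,
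\beq
\la F,F'\ra=\la SF,(R-R^\dagger)F'\ra\leq\la SF,(R+R^\dagger)F'\ra=\sum_u\la\xi,b_u^\dagger\Omega\ra\la b_u^\dagger\Omega,\xi'\ra .
\eeq
Since $\la\xi,b_u^\dagger\Omega\ra=\la f,w_u(a+s)\ra$, the upper bound follows by integrating over $s$.

For the lower bound we use $p_u^\dagger p_{u+e}-q_u^\dagger q_{u+e}=b_u^\dagger b'_{u+e}+b'^\dagger_ub_{u+e}$. The entries of this operator are bounded by those of $B_u$, while its matrix element between $\xi^+$ and $\xi'^+$ is $\la\xi,b_u^\dagger\Omega\ra\la b_{u+e}^\dagger\Omega,\xi'\ra$. Equation~(\ref{ins}) then gives
\beq
\int_0^1ds\,\la f,w_u(a+s)\ra\la w_{u+e}(a+1-s),f'\ra\leq Ca\la f,\T^{2a+1}f'\ra+\negl .
\label{oneu}
\eeq
To sum over $u$ without losing a factor $V$, we localize $f$ and $f'$. Let $\omega_u=\int_0^1ds\,w_u(a+s)$ and
\beq
\chi_u=\sum_{|v-u|\leq C_0a}\omega_v\Big/\sum_v\omega_v .
\eeq
Then $\sum_u\chi_u\leq Ca^2$, and $(1-\chi_u)\omega_{u+e}\leq\sum_{|v-u|>C_0a}(\omega_v\omega_{u+e})^{1/2}$. This vector has norm $\negl$ for $C_0$ large, because $\la w_u(\tau),w_v(\tau')\ra=G(u-v,\tau+\tau')$ obeys (\ref{decay}). We may therefore replace $f,f'$ by $\chi_uf,\chi_uf'$ in the left-hand side of (\ref{oneu}) before applying the inequality. Since $\sum_u\la\chi_uf,\T^{2a+1}\chi_uf'\ra\leq Ca^2\la f,\T^{2a+1}f'\ra$, we obtain (\ref{doeblin}).

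Consider now the real symmetric operator $A=\T^{2a+1}-\kappa\W_0$. For any real unit vector $f$,
\beq
\la f,Af\ra=\la|f|,A|f|\ra-4\la f_+,Af_-\ra\leq1-\kappa+\negl
\eeq
by (\ref{doeblin}). Set $\gamma=\kappa/10a=c\ln^{-8}L$. Every unit vector $f$ in the spectral subspace $\K\leq\gamma$ must then satisfy $\la f,\W_0f\ra\geq1/2$. If this subspace contained two independent states of momentum $k$, we could choose $f$ orthogonal to $\sum_ue^{ik\cdot u}w_u(a)$. This would give $\la f,\W_0f\ra\leq C\gamma^2$, a contradiction. Thus $K$ has at most one eigenvalue $\epsilon_L(k)\leq\gamma$ for each momentum, and
\beq
G(k,\tau)=Z_L(k)e^{-\tau\epsilon_L(k)}+O(e^{-\gamma\tau}).
\label{torusG}
\eeq
Here $Z_L(k)\geq1/2$ when this eigenvalue exists, and we set $Z_L(k)=0$ otherwise. The upper bound in (\ref{doeblin}), applied to the ground state, gives $Z_L(0)\geq1-\negl$.

The band cannot be flat. Let $f$ be the real part of the normalized eigenvector of momentum $k\neq0$, so that $\la f,w_u(\tau)\ra=[Z_L(k)/V]^{1/2}e^{-\tau\epsilon_L(k)}\cos(k\cdot u+\theta)$ with an arbitrary phase $\theta$. We have
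\beq
4\la f_+,\T^{2a+1}f_-\ra=\la|f|,\T^{2a+1}|f|\ra-\la f,\T^{2a+1}f\ra\leq(2a+1)\la f,\K f\ra .
\label{nodal}
\eeq
We bound the left-hand side from below by (\ref{doeblin}), using $\la f_\pm,w_u\ra\geq\la f,w_u\ra_\pm$. The average of $[\cos\theta]_+[\cos(\theta+k\cdot e)]_-$ over $\theta$ is at least $c|k\cdot e|^3$. Hence
\beq
\epsilon_L(k)\geq c\gamma|k|^3 .
\label{cubic}
\eeq

\subsection{Quasi-particle dispersion}

Finite-size effects are exponentially small, whereas $\gamma$ decreases only as a power of $\ln L$. In Appendix~\ref{app_inf} we deduce that $\mu_{+,\Lambda}=\mu_++\negl$, that $G$ differs from its infinite-volume limit by $\negl$ for $0\leq\tau\leq\sqrt L$, and that this limit satisfies
\beq
G(k,\tau)=Z(k)e^{-\tau\epsilon(k)}+O(\tau^{-\infty}),\qquad\epsilon(k)=\frac{k^2}{2m^*}+O(k^4),\qquad0<m^*<\infty ,
\label{prop}
\eeq
uniformly in $k$. The functions $Z(k)$ and $\epsilon(k)\geq ck^2$ are smooth, and the quasi-particle weight $Z\equiv Z(0)$ is at least 1. On the torus, $\bar G(\tau)=Z+\negl$ as soon as $\tau$ exceeds some positive power of $L$.

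In the same appendix we show that, up to an error $O(a^{-\infty})$ in $\ell^1$ norm, the Fourier transform of $e^{-a\epsilon(k)}$ is a probability distribution $Q_a(r)$. It has the symmetry of the lattice, is supported in $|r|\leq a^{3/5}$, and has variance $a/m^*+O(a^{-\infty})$ per component. From (\ref{prop}), for $a\leq L^{1/4}$,
\beq
\Big\|e^{-2aK}b_x^\dagger\Omega-\sum_{x'}Q_a(x-x')e^{-aK}b_{x'}^\dagger\Omega\Big\|=O(a^{-\infty}).
\label{free1}
\eeq

This extends to several particles. Let $\Phi_X=\prod_{x\in X}b_x^\dagger\Omega$, where the $j$ sites of $X$ are at mutual distances at least $a^2$, and let $Q_a(X-X')=\prod_iQ_a(x_i-x_i')$. Then
\beq
\Big\|e^{-2aK}\Phi_X-\sum_{X'}Q_a(X-X')e^{-aK}\Phi_{X'}\Big\|=O(a^{-\infty}).
\label{free}
\eeq
Indeed, the squared norm is a combination of functions $G(X';X'')$ with $X',X''$ near $X$ and time differences at most $4a$. By (\ref{gauss}), (\ref{lower}) and (\ref{decay}), each of them equals $\prod_iG(x_i';x_i'')$ up to $O(e^{-ca^2})$. The squared norm thus reduces to that of a difference of tensor products of one-particle states, to which (\ref{free1}) applies.

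\section{Interactions between quasi-particles}
\label{sec_int}

\subsection{Random-walk representation}

For $X$ at time 0 and $Y$ at time $T$, we define
\beq
u_j(X,T)=\frac1{j!Z^j}\sum_{Y\in\Lambda^j}G(X;Y)=\frac{V^{j/2}}{j!Z^j}\la\bar b^{\dagger j}\Omega,e^{-TK}\Phi_X\ra,\qquad
A_j(T)=\la\bar b^{\dagger j}\Omega,e^{-TK}\bar b^{\dagger j}\Omega\ra .
\eeq
Fix $0<\eta<1/4$, and take $\rho=L^\eta$ and $a=\rho^{1/2}$. For $T\geq a$, Eq.~(\ref{gauss}) gives $u_j\leq1+\negl$. If all distances in $X$ are at least $\rho$, Eq.~(\ref{free}) gives
\beq
u_j(X,T+a)=\sum_{X'}Q_a(X-X')\,u_j(X',T)+\negl .
\label{rw}
\eeq
We can thus follow $j$ independent random walkers, whose steps have law $Q_a$ and duration $a$, until two of them {\it meet}, i.e., are found at a distance smaller than $\rho$. The accumulated error is $\negl$ as long as $T$ is bounded by a power of $L$.

For a separated pair and $a\leq T<2a$, Eqs.~(\ref{lower}) and (\ref{decay}) show that $u_2\geq1-\negl$. Since $u_2$ is always nonnegative, $u_2(X,\tau)$ is at least the probability that the walkers do not meet before time $\tau$, up to $\negl$. Now $A_2/2Z^2$ is the average of $u_2$ over $X$. With the meeting probability computed in Appendix~\ref{app_meet}, we obtain
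\beq
A_2(\tau)\geq2Z^2\left\{1-[1+o(1)]\frac{4\pi\tau}{m^*V\ln(\tau/\rho^2)}\right\}\qquad(L^{3\eta}\leq\tau\leq V).
\label{A2}
\eeq
On the other hand $A_2(V/2)\leq2Z^2+\negl$. Since $A_2$ is decreasing and convex,
\beq
0\leq-A_2'(\tau)\leq\frac C{V\ln L}\qquad(\tau\geq V).
\label{flux}
\eeq

Equation~(\ref{A2}) says that the quasi-particles repel each other no more than impenetrable disks do. For the converse we must show that $u_2$ is small when two walkers meet.

\subsection{Contact amplitude}
\label{subsec_contact}

Let $T\geq V$, $Y_T=e^{-TK}\bar b^{\dagger2}\Omega$, and $u(x)=u_2((0,x),T)$. By translation invariance, $2Z^2u(x)=\la Y_T,\sum_rb_r^\dagger b_{r+x}^\dagger\Omega\ra$. The last vector has norm $O(\sqrt V)$ by (\ref{gauss}), and $\|KY_T\|\leq C/T$. Hence
\beq
|\partial_Tu(x)|\leq C/L .
\label{slow}
\eeq
In the duplicated sector with $2\bar nV+2$ particles and $N_q$ even, we introduce
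\begin{align}
f&=\T^T(\bar p^{\dagger2}-\bar q^{\dagger2})\OO=Y_T\otimes\Omega+\Omega\otimes Y_T,\nonumber\\
\Psi&=\T^T(\bar p^{\dagger2}+\bar q^{\dagger2})\OO=2\,e^{-TK}\bar b^\dagger\Omega\otimes e^{-TK}\bar b^\dagger\Omega,\\
\omega_{xy}(\tau)&=\T^\tau(p_x^\dagger p_y^\dagger+q_x^\dagger q_y^\dagger)\OO=\T^\tau(b_x^\dagger b'^\dagger_y+b'^\dagger_xb_y^\dagger)\OO .\nonumber
\end{align}
The vector $f$ describes two interacting quasi-particles and is odd under $S$. The vector $\Psi$ describes two independent ones and is even. They satisfy $|f|\leq\Psi$.

We first record a bound which carries the correct volume factor. Suppose that $|h|$ is dominated by a positive combination, of bounded total weight, of vectors $\omega_{xy}(\tau)$ with $|x|,|y|,\tau\leq\ell$. Then
\beq
V\la\Psi,|h|\ra\leq C(\ell+\ln^{10}L)^4\|h\|+\negl .
\label{rel}
\eeq
To see this, note that $\Psi=V^{-1}\sum_{x',y'}\omega_{x'y'}(\ln^{10}L)+\negl$ by (\ref{torusG}). The terms with $|x'|,|y'|\leq C(\ell+\ln^{10}L)$ are bounded by the Cauchy-Schwarz inequality. For the others we use the domination of $|h|$: the overlaps are then products of propagators, which are negligible by (\ref{decay}).

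We now show that a sizable value of $u(0)$ would contradict (\ref{flux}). Take $a=(\ln L)^{1/20}$ and
\beq
O_z=(b_z^\dagger b'_z)^2+{\rm h.c.},\qquad\varphi_z(\tau)=\T^\tau(p_z^{\dagger2}-q_z^{\dagger2})\OO=\T^\tau(b_z^{\dagger2}+b'^{\dagger2}_z)\OO .
\eeq
Since $O_z=\frac12[(p_z^\dagger p_z-q_z^\dagger q_z)^2-(p_z^\dagger q_z+q_z^\dagger p_z)^2]$, its entries are bounded in absolute value by those of $CB_z$, and $\pm O_z\leq C(\K+1)$. By (\ref{gap}), any vector $\T^{a+s}h$ of the sector is the sum of a term $\xi\otimes\Omega+\Omega\otimes\xi$, a term with $N=N'$, and a remainder $h_1$ with $\|(\K+1)^{1/2}h_1\|\leq Ce^{-\Delta a}\|h\|$. Because $O_z$ changes $N-N'$ by $\pm4$, only the first terms contribute to its matrix elements, apart from the remainders:
\beq
\la h,\T^{a+s}O_z\T^{a+1-s}h'\ra=\tfrac12\la h,\varphi_z(a+s)\ra\la\varphi_z(a+1-s),h'\ra+O(e^{-\Delta a})\|h\|\|h'\| .
\eeq
For $h,h'\geq0$, Eq.~(\ref{ins}) therefore gives
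\beq
\left|\int_0^1ds\,\la h,\varphi_z(a+s)\ra\la\varphi_z(a+1-s),h'\ra\right|\leq Ca\la h,\T^{2a+1}h'\ra+Ce^{-ca}\|h\|\|h'\| .
\label{pair}
\eeq

We apply this to $h=\chi_zf_+$ and $h'=\chi_zf_-$, where now
\beq
\chi_z=\frac{\sum_{|z'-z|\leq C_0a}\omega_{z'}}{\sum_{z'}\omega_{z'}+\varepsilon V\Psi},\qquad\omega_z=\int_0^1ds\,\omega_{zz}(a+s),\qquad\varepsilon=e^{-c_1a}.
\eeq
This cutoff is invariant under $S$ and satisfies $\sum_z\chi_z\leq Ca^2$ and $\|\chi_z\Psi\|\leq Ca^2/\varepsilon V$. We choose $c_1$ so small that the last term in (\ref{pair}) is $O(e^{-ca}/V^2)$, with a new constant $c$. Furthermore,
\beq
(1-\chi_z)\omega_z\leq\sum_{|z'-z|>C_0a}(\omega_z\omega_{z'})^{1/2}+(\varepsilon V\Psi\omega_z)^{1/2}.
\eeq
The right-hand side has norm $O(e^{-ca})$, by (\ref{decay}) and because $\la\Psi,\omega_{zz}(\tau)\ra\leq C/V$. Equation~(\ref{rel}) then gives $V\la\Psi,(1-\chi_z)\omega_z\ra=O(e^{-ca})$, the powers of $\ln L$ being absorbed in the exponential.

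Since $S$ exchanges $f_+$ and $f_-$ and changes the sign of $\varphi_z$, we have $\la\chi_zf_\pm,\varphi_z\ra=\pm\frac12\la\chi_zf,\varphi_z\ra$. Using $|f|\leq\Psi$ and $|\varphi_z(\tau)|\leq\omega_{zz}(\tau)$, we can remove $\chi_z$ from the integral in (\ref{pair}) at a cost $O(e^{-ca}/V^2)$. By (\ref{slow}), $V\la f,\varphi_z(a+s)\ra=4Z^2u(0)+O(a/L)$. Summing (\ref{pair}) over $z$ and multiplying by $V$, we find
\beq
u(0)^2\leq Ca^3\,V\la f_+,\T^{2a+1}f_-\ra+Ce^{-ca}.
\eeq
The inequality (\ref{nodal}) holds for any real vector, and here $\la f,\K f\ra=-2A_2'(2T)$. With (\ref{flux}) we obtain $u(0)^2\leq Ca^4/\ln L$, i.e.,
\beq
u(0)\leq C(\ln L)^{-2/5}.
\label{contact}
\eeq

\subsection{Two-body amplitude at finite distance}

We first pass to neighboring sites. The equation of motion
\beq
Kb_0^{\dagger2}\Omega=-2t\sum_{|e|=1}b_0^\dagger b_e^\dagger\Omega+b_0^{\dagger2}[U(2n_0+1)-2\mu_{+,\Lambda}]\Omega
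\label{eom}
\eeq
gives $u(e)\leq C|\partial_Tu(0)|+CV\la Y_T,b_0^{\dagger2}(n_0+1)\Omega\ra$. Both $Y_T$ and $\Omega$ are nonnegative in the occupation basis of $b$. By the Cauchy-Schwarz inequality, the last term is therefore at most $Cu(0)^{1/2}[V\la Y_T,b_0^{\dagger2}(n_0+1)^2\Omega\ra]^{1/2}$, and the bracket is bounded by (\ref{gauss}). Thus $u(e)\leq C(\ln L)^{-1/5}$. Next, summing (\ref{tri}) over $y,y',z$ gives $u(x+e)\leq u(x)+2u(e)$. Hence
\beq
u(x)\leq C(\ln L)^{-1/10}\qquad\mbox{for}\quad|x|\leq r_0=(\ln L)^{1/10}.
\label{inner}
\eeq

For $r_0<|x|<L^{1/4}$ we use (\ref{free}) with $a=|x|^{1/2}$. Let $\xi$ be the vector whose norm appears there, with $X=(0,x)$. Then $h=\xi\otimes\Omega+\Omega\otimes\xi$ satisfies the hypothesis of (\ref{rel}) with $\ell=2|x|$, and $2|\la Y_T,\xi\ra|=|\la f,h\ra|\leq\la\Psi,|h|\ra$. As $\ln L\leq|x|^{10}$, Eqs.~(\ref{rel}) and (\ref{slow}) yield
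\beq
u(x)=\sum_{x'}(Q_a*Q_a)(x-x')\,u(x')+O(|x|^{-\infty})+O(a/L).
\label{harm}
\eeq
We compare $u$ with
\beq
\phi(x)=C_1(\ln L)^{-1/10}+\frac5{\ln L}\left(\ln|x|-\frac1{|x|}\right).
\eeq
A Taylor expansion, with $\nabla^2(\ln|x|-1/|x|)=-|x|^{-3}$, shows that averaging $\phi$ with $Q_a*Q_a$ lowers it by at least $ca|x|^{-3}/\ln L$. This exceeds both errors in (\ref{harm}). For $C_1$ large, $u\leq\phi$ at all points outside the annulus that can be reached in one step: we use (\ref{inner}) on the inner side and $u\leq1+o(1)$ on the outer side. The difference $u-\phi$ therefore cannot have a positive maximum in the annulus. We conclude that, uniformly in $T\geq V$,
\beq
u(x)\leq5\eta+o(1)\qquad\mbox{for}\quad|x|\leq L^\eta .
\label{hard}
\eeq

\subsection{Finite-size spectrum}

We can now bound $E_j$ for fixed $j$. Let
\beq
g_L=\frac{2\pi}{m^*\ln L},\qquad T=V+\frac{\lambda V}{g_L},
\eeq
with $\lambda$ fixed. We iterate (\ref{rw}) until two walkers meet or the remaining time is less than $V+a$. When they meet, we remove the other $j-2$ particles by means of (\ref{gauss}) and apply (\ref{hard}). According to Appendix~\ref{app_meet}, the probability that no meeting occurs is at most $e^{-\lambda j(j-1)/2}+o(1)$. Hence
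\beq
\sup_Xu_j(X,T)\leq e^{-\lambda j(j-1)/2}+5\eta+o(1).
\eeq
By (\ref{submult}), the function $j!Z^j\sup_Xu_j(X,T)$ is submultiplicative in $T$. Its asymptotic decay rate is $E_j$, since $\Phi_X$ overlaps the positive ground state. It follows that $E_j\geq-T^{-1}\ln[j!Z^j\sup_Xu_j(X,T)]$. Letting $L\to\infty$, then $\eta\to0$, and finally $\lambda\to\infty$, we obtain
\beq
E_j\geq[1-o(1)]\,\frac{g_L}V\,\frac{j(j-1)}2 .
\label{Ej}
\eeq

\section{Critical behavior}
\label{sec_crit}

We write $\delta P=(P-P_{\rm Mott})(\mu_++\dmu)$ and introduce the running coupling constant
\beq
g=\frac{4\pi}{m^*\ln(1/\dmu)} .
\eeq
Equation~(\ref{press}) states that $\delta P\sim\dmu^2/2g$. From (\ref{cover}) and the convergence of $E(\bar nV)/V$ and $\mu_{+,\Lambda}$,
\beq
\delta P_L-C/L\leq\delta P\leq\delta P_L+\negl,\qquad\delta P_L=\frac1V\max_j(j\,\dmu-E_j).
\label{dP}
\eeq
We are free to choose $L$ as a function of $\dmu$, and we make different choices for the two bounds.

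\subsection{Upper bound on the pressure}

Fix an integer $j_0$, and choose $L$ such that $j_0\leq V\dmu/g_L\leq5j_0$. Then $g_L/g\to1$ as $\dmu\to0$. By (\ref{Ej}), $E_j>j\,\dmu$ for $j=12j_0$, and by convexity the same is true for all larger $j$. Negative values of $j$ do not contribute to $\delta P_L$ either. Only finitely many sectors remain, and (\ref{Ej}) gives
\beq
\delta P\leq[1+o(1)]\frac{(\dmu+g_L/2V)^2}{2g_L}\leq[1+o(1)]\left(1+\frac1{2j_0}\right)^2\frac{\dmu^2}{2g}.
\label{up}
\eeq
The integer $j_0$ can be taken arbitrarily large.

\subsection{Lower bound on the pressure}

We now take $L$ of order $\dmu^{-5}$, so that the term $C/L$ in (\ref{dP}) is negligible, and $\tau=\theta/\dmu$ with $\theta>0$ fixed. The number of quasi-particles is no longer bounded, but the problem reduces to two particles thanks to the Lee-Yang property. We show in Appendix~\ref{app_ly} that
\beq
{\cal F}(z)=\sum_{j\geq0}\frac{A_j(\tau)}{j!^2}z^j
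\eeq
has only negative zeros $-z_l$. As $A_j\leq j!\,\bar G^j$, it is an entire function of order at most 1. Hadamard's formula reads ${\cal F}(z)=e^{A_1z}\prod_l(1+z/z_l)e^{-z/z_l}$, with $\sum_lz_l^{-2}=A_1^2-A_2/2$. Therefore, for $z>0$,
\beq
\ln{\cal F}(z)\geq A_1z-\tfrac14(2A_1^2-A_2)z^2 .
\eeq
We set $z=V\zeta/Z$, with $\zeta=\dmu/g$, and use $A_1=Z+\negl$ together with (\ref{A2}), in which $\eta$ is arbitrarily small. This gives
\beq
V^{-1}\ln{\cal F}\geq\zeta-[1+o(1)]\,g\tau\zeta^2/2 .
\label{Flow}
\eeq

On the other hand, let $\tau_0=\sqrt\tau$. We have $A_j(\tau)\leq e^{-(\tau-\tau_0)E_j}j!\,\bar G(\tau_0)^j$ and $-E_j\leq V\delta P_L-j\,\dmu$. Summing the series, we find
\beq
V^{-1}\ln{\cal F}\leq(\tau-\tau_0)\,\delta P_L+\zeta e^{-(\tau-\tau_0)\dmu}+\negl .
\label{Fup}
\eeq
Equations~(\ref{dP}), (\ref{Flow}) and (\ref{Fup}) imply
\beq
\delta P\geq\frac{\dmu^2}g\left[\frac{1-e^{-\theta}}\theta-\frac12-o(1)\right].
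\eeq
When $\theta\to0$ this matches (\ref{up}), which proves (\ref{press}) at the upper edge.

\subsection{Equation of state}
\label{subsec_eos}

At the lower edge, $K$ is defined with $\mu_{-,\Lambda}$, and holes are created by $b$ rather than $b^\dagger$. The inequalities (\ref{gauss})--(\ref{simon}) are symmetric under this exchange, and the vectors $p_u\OO$ and $(p_xp_y+q_xq_y)\OO$ are still nonnegative. In Sec.~\ref{subsec_gap}, both $S\xi^+$ and the matrix element of $R+R^\dagger$ change sign, which leaves (\ref{doeblin}) unchanged. The right-hand side of (\ref{eom}) also changes sign, but we only used its terms in absolute value. Appendix~\ref{app_ly} covers both cases. The proof therefore applies to holes, with their own mass $m_-^*$.

The pressure is convex, so its derivative at $\dmu$ lies between the difference quotients on $[(1-\theta)\dmu,\dmu]$ and $[\dmu,(1+\theta)\dmu]$. Using (\ref{press}) and letting $\theta\to0$, we obtain (\ref{main}) for either one-sided derivative. A Legendre transform gives the ground-state energy per site at density $\bar n\pm\delta n$,
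\beq
e(\bar n\pm\delta n)=e_0\pm\mu_\pm\delta n+\frac{2\pi}{m^*_\pm}\frac{\delta n^2}{|\ln\delta n|}[1+o(1)].
\eeq
This is Schick's formula,\cite{Schick71} with the boson mass replaced by the quasi-particle mass. The weight $Z$ has dropped out, and the interaction enters only through $\mu_\pm$ and $m^*_\pm$.

\section{Summary and conclusion}
\label{sec_conclu}

We have derived the critical behavior of the two-dimensional Bose-Hubbard model at the density-driven Mott transition from the sole assumption that the insulator is gapped:
\begin{itemize}
\item the critical propagator is that of a quasi-particle with quadratic dispersion, finite mass and weight $Z\geq1$ [Eq.~(\ref{prop})]. In particular $z=2$.
\item the quasi-particles repel each other at every value of $t/U$ for which the lobe is open. At length scale $L$, their coupling constant is $2\pi/m^*\ln L$ to leading order.
\item the density is continuous at the edges of the lobe, and the compressibility $\delta n/\dmu$ diverges as $(m^*_\pm/4\pi)\ln(1/\dmu)$ [Eq.~(\ref{main})].
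\end{itemize}

The divergence found numerically in Ref.~\onlinecite{Rancon11} is thus an exact property of the model, and its amplitude is fixed by the one-particle spectrum. This relation can serve as a test of NPRG or Monte Carlo calculations anywhere along a lobe.

Our estimates are not uniform as the gap closes, and they say nothing about the multicritical point. We have not proved that the doped system has a condensate, nor obtained the subleading term, which should involve the scattering length of the quasi-particles. Equation~(\ref{main}) controls the ratio $\delta n/\dmu$ and not the pointwise derivative of the density. In three dimensions, where the leading term itself depends on the scattering length, a finer analysis of the two-body problem would be required.

\appendix

\section{Finite-size effects}
\label{app_fs}

Let $\Lambda'$ be the double cover of $\Lambda$. Its Hamiltonian is that of the duplicated system on $\Lambda$, except that the two copies are exchanged on the bonds which cross a fixed line. In other words, the hopping of $q$ changes sign on these bonds. A closed loop which crosses the line an odd number of times then has weight $1-1=0$ instead of 2. The partition functions thus satisfy $\Xi_{\Lambda'}\leq\Xi_\Lambda^2$ for all $\beta$ and $\mu$, so that $P_{\Lambda'}\leq P_\Lambda$. The two Hamiltonians differ on $O(L)$ bonds, each with a bounded ground-state expectation value. Hence $P_\Lambda-P_{\Lambda'}\leq C/L$, and (\ref{cover}) follows by summing over the sequence of lattices.

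Now take $\mu=\mu_0$ and $\beta=V^2$. The gap is at least $\Delta$, and the partition function at unit temperature is at most $e^{CV}$ when energies are measured from the ground state. The thermal propagator is therefore $G_0(r,\tau)+G_0(r,\tau-\beta)$ up to $O(e^{-c\beta})$, and it decays exponentially with $r$.

An odd loop contains two jumps at a distance at least $L/2-2$. We cut both, and assign the creation end of the first and the annihilation end of the second to the copy $b'$. All other operators are assigned to $b$. Whichever way the two arcs of the loop connect the four ends, each arc joins an $e_+$ to an $e_-$. The copy $b'$ then supplies a propagator $O(e^{-cL})$, and the sum over the two jumps costs only a power of $L$. Thus odd loops have total weight $O(e^{-cL})$, with or without an open path.

It follows that $\Xi_{\Lambda'}/\Xi_\Lambda^2=1-O(e^{-cL})$, and that the $p$ propagators of the two systems agree up to $O(e^{-cL})$. On $\Lambda'$, the $p$ propagator is the sum of $G_0$ over the two lifts of $r$, one of which is exponentially small. This proves the convergence of $E(\bar nV)/V$ and $G_0$.

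\section{Local bounds}
\label{app_loc}

Consider a ground state of $K'=K-\frac U4n_u^2$ in the full Fock space. Replacing the state of one site $r$ by the vacuum cannot lower the energy. The terms of $K'$ which involve $r$ therefore have a nonpositive expectation value, and
\beq
\frac U4\la n_r^2\ra\leq C\la n_r\ra+t\sum_{|e|=1}\la n_r+n_{r+e}\ra .
\eeq
Choosing $r$ so as to maximize $\la n_r^2\ra$, we find $\la n_r^2\ra\leq C$ on every site. Since $K\geq0$, the lowest eigenvalue of $K'$ is at least $-C$, i.e., $n_u^2\leq C(K+1)$. Consequently $\nu_u^2$ and $B_u$ are bounded by $C(\K+1)$, and $\|e^{-(\K-\lambda B_u)}\|\leq C$ for some fixed $\lambda>0$.

Expand $\T=e^{-\K}$ over histories in the occupation basis. Let $J$ be the sum of $\int_0^1\nu_u^2\,ds$ and of the numbers of jumps and color changes which involve $u$. Relative to $\T$, the operator $\int_0^1ds\,\T^sB_u\T^{1-s}$ multiplies the weight of a history by at most $CJ$, whereas $e^{-(\K-\lambda B_u)}$ multiplies it by at least $e^{2cJ}$ for some $c>0$. Since $J\leq a+Ce^{-ca}e^{2cJ}$, we have, entry by entry,
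\beq
\int_0^1ds\,\T^sB_u\T^{1-s}\leq Ca\,\T+Ce^{-ca}e^{-(\K-\lambda B_u)} .
\eeq
This implies (\ref{ins}).

\section{Infinite-volume propagator}
\label{app_inf}

By (\ref{torusG}), $\sum_rG_0(r,\tau)=e^{-(\mu_{+,\Lambda}-\mu_0)\tau}[Z_L(0)+O(e^{-\gamma\tau})]$. We compare this quantity on the lattices of sides $L$ and $2L$, at times $\sqrt L$ and $2\sqrt L$, using Appendix~\ref{app_fs}. We find that $\mu_{+,\Lambda}$ and $Z_L(0)$ converge with errors $\negl$. The same is then true of $G(k,\tau)$ for $0\leq\tau\leq\sqrt L$. In the rest of this appendix $G$ denotes the limit. By (\ref{decay}), its $l$th derivatives with respect to $k$ are $O(\tau^l)$ for $\tau\geq1$.

Given a large time $\tau_1$, we choose $L$ of order $\exp(\tau_1^{1/100})$, so that $\gamma\geq c\tau_1^{-0.08}$. Any momentum $k$ lies within $O(1/L)$ of an allowed momentum of this torus. Equations~(\ref{torusG}) and (\ref{cubic}) then give
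\beq
G(k,\tau)=Z_1e^{-\tau\epsilon_1}+O(\tau_1^{-\infty})\qquad(\tau_1\leq\tau\leq\tau_1^{10}),
\label{single}
\eeq
where $Z_1$ and $\epsilon_1\geq0$ depend on $k$ and $\tau_1$, and either $Z_1=0$ or $\epsilon_1\geq c\tau_1^{-0.08}|k|^3-O(\tau_1^{-\infty})$. Taking $\tau_1=\tau$, we see that $G(k,\tau)=O(\tau^{-\infty})$ for $|k|\geq\tau^{-1/4}$.

For $|k|\leq c/\tau_1$, both $G(k,\tau_1)$ and $G(k,2\tau_1)$ exceed $1/2$. The functions
\beq
\frac1{\tau_1}\ln\frac{G(k,\tau_1)}{G(k,2\tau_1)},\qquad\frac{G(k,\tau_1)^2}{G(k,2\tau_1)}
\label{approx}
\eeq
are smooth on this disk, with $l$th derivatives $O(\tau_1^l)$, and they agree with $\epsilon_1$ and $Z_1$ up to $O(\tau_1^{-\infty})$. By (\ref{single}) they change by $O(\tau_1^{-\infty})$ when $\tau_1$ is multiplied by a factor between 1 and 2. By interpolation, so do their derivatives. Their Taylor coefficients at $k=0$ therefore converge faster than any power of $1/\tau_1$.

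We choose, by Borel's lemma, smooth functions $\epsilon(k)$ and $Z(k)$ with the limiting Taylor series and the symmetry of the lattice. For $|k|\leq\tau^{-1/4}$ and $\tau_1=\tau^{1/10}$, Taylor's formula shows that they differ from (\ref{approx}) by $O(\tau^{-\infty})$. Symmetry gives $\epsilon(k)=k^2/2m^*+O(k^4)$, with $1/m^*$ finite. The lower bound on $\epsilon_1$, taken at $|k|=\tau_1^{-2}$, excludes $1/m^*\leq0$. We can thus choose $\epsilon(k)\geq ck^2$ in the whole Brillouin zone, and (\ref{prop}) holds for all $k$.

Expanding $e^{-a\epsilon(k)}$ about $e^{-ak^2/2m^*}$, we see that, up to an arbitrarily high power of $1/a$, its Fourier transform is a Gaussian multiplied by $1+\sum_{l\geq1}a^{-l}\Pi_l(r/\sqrt a)$. Here the sum is finite and $\Pi_l$ is a polynomial of degree at most $4l$. This factor is positive for $|r|\leq a^{3/5}$ and large $a$. Outside this disk, the Fourier transform has $\ell^1$ norm $O(a^{-\infty})$, even when weighted by a power of $|r|$, since $\epsilon$ is smooth. We define $Q_a$ by discarding its negative values and its values outside the disk, and normalizing.

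\section{Meeting probabilities}
\label{app_meet}

Let $\pi(\tau)$ be the probability that two walkers, initially uniform and independent, meet before time $\tau$. Their relative position after a time $\tau'$ has the distribution with Fourier transform $e^{-2\tau'\epsilon(k)}$, up to $\negl$. For $\rho^2\ll\tau'\ll V$, its value at distances $O(\rho)$ is $(m^*/4\pi\tau')[1+o(1)]$. Let $D$ be the disk of radius $\rho$. The mean time spent in $D$ during an interval $\tau$ is $\tau|D|/V$.

We set $\tau'=\tau/\ln L$, with $L^{3\eta}\leq\tau\leq V$. A walk which starts in $D$ spends there, during the next interval $\tau'$, a mean time at least $|D|(m^*/4\pi)\ln(\tau'/\rho^2)[1-o(1)]$. The strong Markov property at the first meeting gives
\beq
\pi(\tau)\leq[1+o(1)]\frac{4\pi\tau}{m^*V\ln(\tau/\rho^2)} .
\label{piup}
\eeq
For $\tau\geq V$, summing the Fourier series over time shows that the mean time spent in $D$, from any starting point, is at most $|D|[\tau/V+(m^*/4\pi)\ln(V/\rho^2)+O(1)]$. For $\tau=\lambda_0V/g_L$ we deduce $\pi(\tau)\geq\lambda_0/(1+\lambda_0)-o(1)$. We also have $\pi(\tau)\leq C\lambda_0$, by applying (\ref{piup}) to successive intervals of length $V$.

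Consider now $j$ uniform and independent walkers. When a given pair first meets, any other pair contains a walker which is still uniform and independent of the others. The probability that both pairs meet is therefore at most $2\pi(\tau)^2$. By inclusion-exclusion, some pair meets with probability at least $\lambda_0j(j-1)/2-C\lambda_0^2-o(1)$.

From an arbitrary initial condition, the walkers become uniform up to $o(1)$ in total variation after a time $V\sqrt{\ln L}\ll V/g_L$. We divide the interval $\lambda V/g_L$ into blocks of length $\lambda_0V/g_L$, each preceded by such a mixing time. Letting $L\to\infty$ and then $\lambda_0\to0$, we find that the probability of no meeting is at most $e^{-\lambda j(j-1)/2}+o(1)$.

\section{Lee-Yang property}
\label{app_ly}

We represent states by polynomials, with $b_r^\dagger=z_r$ and $b_r=\partial/\partial z_r$. A polynomial is called stable if it vanishes identically or has no zero when ${\rm Re}\,z_r>0$ for all $r$. By Hurwitz's theorem this class is closed under limits. We use two known results:
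\begin{enumerate}
\item For $0<\sigma\leq1$, the linear map $z_r^l\mapsto\sigma^{l^2}z_r^l$ preserves stability. This is the multivariate P\'olya-Schur theorem applied to Laguerre's multiplier sequence.\cite{Borcea09}
\item If $P_1$ and $P_2$ are stable, so is $P_1(\partial/\partial z)P_2(z)$ (Lieb-Sokal lemma\cite{Lieb81}).
\end{enumerate}
The exponentials of the hopping and chemical-potential terms act as linear substitutions with nonnegative coefficients, and also preserve stability. By Trotter's formula, so does $e^{-\tau K}$. In particular $\Omega$ is stable, being the normalized limit of $e^{-\tau K}\prod_rz_r^{\bar n}$.

If ${\rm Re}\,w>0$, the polynomial $1+w\sum_rz_r/(M\sqrt V)$ is stable, because a product of two numbers in the right half plane is never negative. Thus, for $w,w'$ in the right half plane,
\beq
\Omega(\partial/\partial z)\,(1+w'\bar b/M)^M\,e^{-\tau K}\,(1+w\bar b^\dagger/M)^M\,\Omega(z)
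\eeq
is stable. Its terms of highest degree in $z$ do not cancel, so it is not identically zero. We let $z\to0$ and then $M\to\infty$. The limit is ${\cal F}(ww')$, and the convergence is locally uniform in $w,w'$ since $A_j\leq j!\,C^j$. As ${\cal F}(0)=1$, Hurwitz's theorem shows that ${\cal F}(ww')\neq0$. The products $ww'$ cover the complement of the half line $(-\infty,0]$, so that all zeros of ${\cal F}$ are negative. The argument is the same when $\bar b$ and $\bar b^\dagger$ are exchanged.

\end{document}
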